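# Sharp computational phase transitions in Gaussian multi-index models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two conjectures describe what efficient algorithms can learn in Gaussian index models of dimension $d$. The first is coarse: if the response says nothing about the first two moments of the hidden indices, then $O(d)$ samples do not suffice. The second is sharp: when $n/d\to\alpha$, no polynomial-time estimator exceeds the overlap of Bayes approximate message passing (AMP). We prove that the two conjectures are equivalent for single-index models, and also for the class of all sequence multi-index models, under a mild noise condition. The proof is an average-case reduction. It turns any estimator that beats AMP by a constant, for one channel and one value of $\alpha$, into an estimator that learns a model of generative exponent at least three from linearly many samples. In particular, under the coarse conjecture, the spectral threshold of Krzakala, Mergny and Piccolo is the weak-recovery threshold for all polynomial-time algorithms.

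## 1. Introduction

In a Gaussian multi-index model, a response depends on a Gaussian covariate in $\mathbb R^d$ only through $r$ hidden linear projections. When the number of samples satisfies $n/d\to\alpha$, statistical physics predicts that the best accuracy achievable in polynomial time is that of Bayes AMP [2, 4, 28]. This accuracy is given by a finite-dimensional recursion, the state evolution. If the response is uninformative about the mean of the projections, efficient weak recovery should begin at an explicit ratio $\alpha_c$.

The algorithmic half of the threshold prediction is now a theorem. Following [12, 17, 21, 23], Krzakala, Mergny and Piccolo [18] showed that a matrix-valued spectral method succeeds for every $\alpha>\alpha_c$, and that no other preprocessing lowers this threshold. The other half asserts that no efficient algorithm of any kind does better. It is what would make $\alpha_c$ a property of the problem, and it has been proved only for restricted classes of algorithms. An unconditional proof is beyond current complexity theory. The natural goal is therefore a reduction from a weaker assumption, ideally one that involves no threshold at all.

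The theory of the generative exponent supplies such an assumption. Suppose that, given the response, the hidden index still has mean zero and unit variance. Then statistical-query and low-degree algorithms need at least of order $d^{3/2}$ samples [11]. We use only a weak form of the corresponding conjecture: for such models, polynomial-time algorithms need more than $O(d)$ samples.

In this work, we show that this coarse statement implies the entire sharp prediction, at every $\alpha$ and for all polynomial-time estimators. Since the coarse statement is a special case of the prediction, the two are equivalent. Equivalently, a constant-factor improvement on $\alpha_c$ for a single channel would improve a conjectured sample complexity by a power of $d$.

There are two difficulties. The reduction starts from data with no first- or second-order signal and must create both, without knowing the hidden direction. It must also create them up to the exact threshold, so it cannot lose any constant factor.

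To create second-order signal, we simulate a Gaussian model whose posterior is explicit. Its precision matrix is a shift of the optimal spectral matrix of [12, 18], and it is positive definite throughout the stable regime. We draw linearly many posterior samples and align them with the given data. To create first-order signal, we run the conditioning argument behind state evolution backwards for $O(\log d)$ steps. The total error has squared Frobenius norm $O(\log d)$, which a small amount of noise absorbs at polynomial cost.

### 1.1. Notation

We write $\|\cdot\|$ for the Euclidean or Frobenius norm and $\preceq$ for the Loewner order. A random matrix is *standard* if its entries are independent $\mathcal N(0,1)$ variables, and $\gamma$ denotes its law. A *frame* is a matrix with orthonormal columns, and $\operatorname{pol}(M)$ is a frame with $M=\operatorname{pol}(M)(M^\top M)^{1/2}$. Constants $K,c>0$ may change from line to line but never depend on $d$. We write w.h.p. for probability $1-o(1)$.

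Fix $\ell,r\ge1$, put $h=\ell r$, and identify $\mathbb R^{\ell\times r}$ with $\mathbb R^h$. Covariances of random $\ell\times r$ matrices are operators on this space. We write $\operatorname{Tr}$ for the trace of such operators and $\operatorname{tr}$ for that of $r\times r$ matrices. For a symmetric $r\times r$ matrix $B$, let $\underline B$ be the operator $s\mapsto sB$. A random symmetric operator $J$ defines a linear map $\mathcal A_J$ on symmetric $r\times r$ matrices by
$$\operatorname{tr}\big(B'\mathcal A_J[B]\big)=\mathbb E\operatorname{Tr}\big(\underline{B'}J\underline BJ\big).$$
This map is self-adjoint and preserves positive semidefiniteness. We denote its operator norm by $\|\mathcal A_J\|$. For $\ell=1$, we have $\mathcal A_J[B]=\mathbb E[JBJ]$.

### 1.2. Model

A *channel of type $(\ell,r)$* is a Markov kernel $P$ from $\mathbb R^{\ell\times r}$ to a Euclidean space. Let $W\in\mathbb R^{d\times r}$ be a uniformly random frame. We observe $n=\lfloor\alpha d\rfloor$ independent samples
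$$x_i\in\mathbb R^{\ell\times d}\ \text{standard},\qquad y_i\sim P(\,\cdot\mid x_iW).\tag{1.1}$$
The case $\ell=1$ is the multi-index model, and $\ell=r=1$ is the single-index model. For $\ell>1$ this is the sequence multi-index model, which includes low-rank attention networks [27]. The channel is fixed and known.

A channel is *noisy* if its output depends on the input $s$ only through $\rho s+\sqrt{1-\rho^2}\,z$, for some $\rho\in(0,1)$ and an independent standard $z$. It has *generative exponent at least three* if $\mathbb E[s\mid y]=0$ and $\operatorname{Cov}(s\mid y)=I$ when $s$ is standard.

**Assumption 1.** We have $P(dy\mid s)=p(y\mid s)\nu(dy)$ for a $\sigma$-finite measure $\nu$. For every $y$, the function $p(y\mid\cdot)$ is continuous almost everywhere and satisfies $p(y\mid s)\ge c_ye^{-K_y\|s\|^2}$ for some $c_y,K_y>0$.

Every noisy channel satisfies Assumption 1. So does $y=\varphi(s)+\sigma z$, for any $\sigma>0$ and any almost everywhere continuous $\varphi$ of at most linear growth. This covers phase retrieval with link $|s|$ and two-layer ReLU networks. Committee machines and parities with any positive rate of label noise are also covered.

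An *estimator* returns $\widehat W\in\mathbb R^{d\times r}$ with $\|\widehat W\|_{\rm op}\le1$. Its overlap is the matrix
$$\operatorname{Ov}(\widehat W)=W^\top\widehat W\widehat W^\top W.$$
It achieves *weak recovery* if $\operatorname{tr}\operatorname{Ov}(\widehat W)\ge c$ w.h.p. We also allow side information. A *hint* is a noiseless measurement $(\xi,\xi W)$ with a fresh standard row vector $\xi$.

For $0\preceq Q\prec I$, put $V=I-Q$. Let $\eta,\chi$ be independent and standard, and set $\omega=\eta Q^{1/2}$, $s=\omega+\chi V^{1/2}$ and $y\sim P(\cdot\mid s)$. Define
$$g_Q(y,\omega)=\big(\mathbb E[s\mid y,\omega]-\omega\big)V^{-1},\qquad F(Q)=\mathbb E[g_Q^\top g_Q].$$
The state evolution with $\varepsilon d$ hints is
$$Q_0^\varepsilon=\varepsilon I,\qquad Q_{j+1}^\varepsilon=I-(1-\varepsilon)\big(I+\alpha F(Q_j^\varepsilon)\big)^{-1}.$$
By Lemma 3.1 it is nondecreasing in $j$ and in $\varepsilon$, so we may define
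$$Q_{\rm AMP}(\alpha)=\lim_{\varepsilon\downarrow0}\lim_{j\to\infty}Q_j^\varepsilon .$$
Under the usual regularity conditions on $g_Q$, Bayes AMP with $\varepsilon d$ hints attains the overlap $Q_j^\varepsilon$ after $j$ iterations [16, 27, 28]. Our proofs do not use this fact.

We count running time with the usual idealization for Gaussian reductions: Gaussian sampling and standard linear algebra are exact. The reduction depends on $P$ only through finitely many real constants, finitely many piecewise linear functions, and samples from finitely many fixed distributions. We take these as given. In a non-uniform model they can be supplied as advice. Integrals of fixed dimension are needed only to inverse-polynomial accuracy, because such errors are absorbed in (2.4) below.

### 1.3. Main results

Our main result is an unconditional reduction.

**Theorem 1.1.** *Let $P$ be a channel of type $(\ell,r)$ satisfying Assumption 1, and let $\alpha,\delta>0$. There exist constants $\varepsilon_1,c,c',K>0$, a noisy channel $\widetilde P$ of type $(\ell r,1)$ with generative exponent at least three, and a polynomial-time oracle algorithm $\mathcal R$ with the following property for all large $d$.*

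*Suppose that an estimator, given $\lfloor\alpha d\rfloor$ samples from $P$ and $\lfloor\varepsilon_1d\rfloor$ hints in dimension $d$, satisfies*
$$\mathbb P\big(\operatorname{Ov}(\widehat W)\not\preceq Q_{\rm AMP}(\alpha)+\delta I\big)\ge\delta.\tag{1.2}$$
*Give $\mathcal R$ oracle access to this estimator, together with $Km$ samples from $\widetilde P$ in dimension $m=\lfloor cd\rfloor$ with hidden unit vector $v$. Then $\mathcal R$ returns a unit vector $\hat v$ with $|\langle\hat v,v\rangle|\ge c'$ with probability at least $0.9$.*

The corresponding hardness assumption is the following.

**Conjecture GE($\ell$).** Let $\widetilde P$ be a noisy channel of type $(\ell,1)$ with generative exponent at least three, and let $K,c>0$. No polynomial-time algorithm using $Km$ samples in dimension $m$ returns a unit vector with $|\langle\hat v,v\rangle|\ge c$ with probability at least $0.9$ for infinitely many $m$.

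**Theorem 1.2.** *Consider the following statement.*

> AMP($\ell,r$): *for every channel of type $(\ell,r)$ satisfying Assumption 1 and every $\alpha>0$, every polynomial-time estimator using $o(d)$ hints satisfies* $\operatorname{Ov}(\widehat W)\preceq Q_{\rm AMP}(\alpha)+o_{\mathbb P}(1)I$.

*Then* GE($\ell r$) *implies* AMP($\ell,r$), *and* AMP($\ell,1$) *implies* GE($\ell$). *In particular,* AMP($1,1$) *is equivalent to* GE($1$). *Moreover,* AMP($\ell,r$) *holds for all $\ell,r$ if and only if* GE($\ell$) *holds for all $\ell$.*

No stability or genericity condition is imposed on $\alpha$. We next specialize to the spectral transition.

**Corollary 1.3.** *Let $P$ be a channel of type $(1,r)$ satisfying Assumption 1, with $\mathbb E[s\mid y]=0$. Put $C(y)=\mathbb E[s^\top s\mid y]$ and $\alpha_c=1/\|\mathcal A_{C(y)-I}\|$. If* GE($r$) *holds and $\alpha<\alpha_c$, then every polynomial-time estimator has $\operatorname{Ov}(\widehat W)\to0$ in probability.*

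The converse is [18, Theorems 1.5 and 1.10]: if $C(y)\succeq cI$ almost surely, then a spectral estimator achieves weak recovery without hints for every $\alpha>\alpha_c$. For such channels, under GE($r$), the polynomial-time threshold is thus exactly $\alpha_c$.

**Remark 1.4 (The assumption).** GE(1) is a weak form of the prediction of [11]. For $\ell>1$ we have not seen the conjecture stated, but the low-degree evidence is the same. As in [11], the squared norm of the degree-$D$ likelihood ratio is the expectation of the degree-$D$ truncation of $(1+\sum_{k\ge3}\lambda_k^2\langle v,v'\rangle^k)^n$. Here $v,v'$ are independent uniform unit vectors and $\lambda_k^2\le\binom{k+\ell-1}{k}$. Since $\mathbb E\langle v,v'\rangle^j\le(D/m)^{j/2}$ for $j\le D$, this norm tends to one when $n=O(m)$ and $D=o(m^{1/3})$.

**Remark 1.5 (Scope).** The reduction is black-box, so it applies equally to quantum or subexponential-time estimators. We do not derive GE from planted clique or from lattice problems. For $r>1$ we need the sequence version of the conjecture, even when $\ell=1$. Some noise is necessary, because lattice reduction beats AMP in noiseless phase retrieval [1, 26]. Assumption 1 is not the weakest conceivable noise condition: it excludes $y=s^2+\sigma z$.

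### 1.4. Related work

**Message passing and spectral methods.** The AMP prediction was developed in [2, 4, 27, 28]. Optimal spectral thresholds were obtained in [21, 23] for single-index models and in [12, 17, 18] for multi-index models. The optimality statements there compare spectral methods with one another.

**Restricted classes of algorithms.** Bayes AMP is optimal among first-order methods with a bounded number of iterations [9]. For the spiked Wigner model, optimality among low-degree polynomials was established in increasing generality in [24, 25, 19, 15], the last reaching every sublinear degree. For index models, statistical-query and low-degree bounds identify the exponent of the sample complexity [10, 11, 13]. Such bounds do not by themselves exclude polynomial-time algorithms, and the general low-degree conjecture is false [22].

**Average-case reductions.** Reductions from planted clique and its variants give thresholds for sparse problems up to factors that grow with the dimension [5, 7, 8, 20]. Ding, Hua, Slot and Steurer [14] obtain a sharp recovery threshold for block models, from a low-degree conjecture for detection at that same threshold. We know of no earlier published reduction that gives the exact constant for multi-index models. Two of our ideas have precedents. Bandeira, Kunisky and Wein [3] hid a planted vector in a simulated random matrix by replacing one of its eigenspaces, and Section 5 is in that spirit. Section 6 reverses the conditioning technique of Bolthausen [6].

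### 1.5. Overview

Section 2 splits the reduction into three propositions. Section 3 studies state evolution, and Section 4 analyzes the auxiliary Gaussian model. Sections 5 and 6 construct the second-order and first-order signal, respectively. Section 7 proves the main results. Appendix A collects four elementary facts.

## 2. Outline of proofs

### 2.1. Planted instances

Let $\lambda$ be the law of a pair $(a,s)$, where $a$ is a label and $s\in\mathbb R^{\ell\times r}$. An *instance* of $\lambda$ is a triple $(\mathbf a,X,W)$ such that $W$ is a frame and, given $W$,
$$x_i=s_iW^\top+\xi_i(I-WW^\top),\qquad i\le n.$$
Here the pairs $(a_i,s_i)$ are independent with law $\lambda$, and the $\xi_i$ are independent and standard. The matrix $X\in\mathbb R^{n\ell\times d}$ stacks the $x_i$. To *rotate* an instance is to replace $(X,W)$ by $(XO,O^\top W)$ for a fresh Haar orthogonal matrix $O$. The model (1.1) is a rotated instance with $a=y$.

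Our algorithms output a matrix $\widehat X$ that can be coupled with an exact instance $X$. Throughout, an algorithm may abort, and a coupling may fail, on an event of probability $o(1)$.

### 2.2. Reduction to a stable fixed point

Let $\rho\in(0,1)$, and let $\phi=(\phi_e)$ be a finite family of nonnegative, continuous, compactly supported functions with $\sum_e\phi_e\le1$. The channel $P_{\phi,\rho}$ draws $u=\rho s+\sqrt{1-\rho^2}z$ and outputs the symbol $e$ with probability $\phi_e(u)$. With the remaining probability it outputs $u$ itself, and we call this output *exceptional*.

Given a channel and a matrix $Q$, the *residual law* is the law of the label $a=(y,\omega)$ and the variable $\chi-\mathbb E[\chi\mid a]$, in the notation of Section 1.2.

We say that a law of $(a,s)$ is *$\alpha$-stable* if two conditions hold. First,
$$s=b+\Gamma^{1/2}z,\tag{2.1}$$
where $b$ is bounded, $\mathbb E[b\mid a]=0$, $\Gamma\succ0$ is a fixed operator, and $z$ is standard and independent of $(a,b)$. Second, with $C(a)=\operatorname{Cov}(s\mid a)$,
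$$\alpha\|\mathcal A_{C(a)-I}\|<1.\tag{2.2}$$

**Proposition 2.1.** *Let $P$ satisfy Assumption 1, let $\varepsilon\in(0,1)$, and put $\alpha'=(1+\varepsilon/3)\alpha$. For every sufficiently small $p_0>0$ there exist $\phi$, numbers $\rho<\rho'<1$, probability measures $\nu_e$, and $\beta\in(\varepsilon/6,\varepsilon/3)$ such that the following hold.*

*(a) For almost every $s$, $\sum_eP_{\phi,\rho}(e\mid s)\nu_e\le P(\cdot\mid s)$. The output of $P_{\phi,\rho}$ is exceptional with probability at most $p_0$.*

*(b) Let $F'$ be the function $F$ of the channel $P'=P_{\phi,\rho'}$, and define $Q_j=I-V_j$ by*
$$V_0^{-1}=(1+\beta)I,\qquad V_{j+1}^{-1}=(1+\beta)I+\alpha'F'(Q_j).\tag{2.3}$$
*Then $Q_j\preceq Q_j^\varepsilon$, and $Q_j$ increases to a limit $Q_*\prec I$. Moreover, $\|Q_*-Q_j\|\le K\theta^j$ for some $\theta<1$.*

*(c) The residual law $\lambda_*$ of $P'$ at $Q_*$ is $\alpha'$-stable.*

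### 2.3. Creating second-order signal

The next proposition already contains the sharp constant: condition (2.2) is the spectral criterion of Corollary 1.3.

**Proposition 2.2.** *Let $\lambda$ be $\alpha$-stable. There exist a noisy channel $\widetilde P$ of type $(h,1)$ with generative exponent at least three, constants $c,K$, and a polynomial-time algorithm with the following property whenever $n/d\to\alpha$ and $m\le cd$.*

*The algorithm maps $Kd$ samples from $\widetilde P$ in dimension $m$ to labels $\mathbf a$, a matrix $\widehat X\in\mathbb R^{n\ell\times d}$, and a linear map $U:\mathbb R^m\to\mathbb R^{d\times r}$. For every hidden unit vector $v$, the output can be coupled with an instance $(\mathbf a,X,W)$ of $\lambda$ so that*
$$\|\widehat X-X\|=O_{\mathbb P}(1),\qquad\|W-Uv\|=o_{\mathbb P}(1),\qquad\|U\|_{\rm op}\le K\ \text{w.h.p.}$$

### 2.4. Creating first-order signal

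In the setting of Proposition 2.1, put $q_0=\beta/(1+\beta)$ and
$$d_0=\lfloor\varepsilon d/10\rfloor,\quad d_1=d-d_0-r,\quad n'=\lfloor\alpha'd_1\rfloor,\quad k=\lceil\log d/\log(1/\theta)\rceil,\quad d_*=d_1-kr.$$
Note that $n'\ge\lfloor\alpha d\rfloor$ for large $d$, and that $n'/d_*\to\alpha'$.

**Proposition 2.3.** *There is a polynomial-time algorithm that maps labels $\mathbf a$ and a matrix $\widehat X_*\in\mathbb R^{n'\ell\times d_*}$ to labels $\mathbf y'$, a matrix $\widehat X\in\mathbb R^{n'\ell\times d}$, and a frame $\mathsf E\in\mathbb R^{d\times d_*}$. If $(\mathbf a,X_*,W_*)$ is an instance of $\lambda_*$, then the output can be coupled with an instance $(\mathbf y',X,W)$ of $P'$ such that*
$$\|\widehat X-X\|^2\le2\|\widehat X_*-X_*\|^2+O_{\mathbb P}(\log d),\tag{2.4}$$
$$W=B+\mathsf EW_*V_k^{1/2},\qquad B^\top B=Q_k.\tag{2.5}$$
*The first $r$ rows of $W$ equal $\sqrt{q_0}\,I$, and the next $d_0$ rows vanish.*

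Identity (2.5) explains the theorem. The part $B$ accounts for at most the AMP overlap. Any excess must come from $W_*$, and hence from $v$.

## 3. State evolution

### 3.1. Monotonicity and derivatives

**Lemma 3.1.** *For any channel, put $J_Q=\partial_\omega g_Q$.*

*(a) Let $Q\preceq Q'$, and let $\omega'$ be obtained from $\omega$ by an independent Gaussian increment, with $s=\omega'+\chi'(I-Q')^{1/2}$. Write $g=g_Q(y,\omega)$ and $g'=g_{Q'}(y,\omega')$. Then $\mathbb E[g'\mid y,\omega]=g$, and so*
$$F(Q')-F(Q)=\mathbb E[(g'-g)^\top(g'-g)]\succeq0.$$

*(b) We have $J_Q=\underline V^{-1/2}(\operatorname{Cov}(\chi\mid y,\omega)-I)\underline V^{-1/2}$. The maps $F$ and $Q\mapsto\mathcal A_{J_Q}$ are continuous. For $D\succeq0$ with $Q+D\prec I$,*
$$F(Q+D)-F(Q)=\int_0^1\mathcal A_{J_{Q+tD}}[D]\,dt.\tag{3.1}$$

*(c) For the channel $P_{\phi,\rho}$, both $F$ and $J_Q$ are uniformly bounded, and every residual law satisfies (2.1). Moreover, $\|g_Q\|\le K(1+\|u\|+\|\omega\|)$ and*
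$$\|g_{Q'}(y,\omega')-g_Q(y,\omega)\|\le K\|\omega'-\omega\|+K\|Q'-Q\|(1+\|u\|+\|\omega\|).\tag{3.2}$$

*Proof.* (a) Gaussian regression gives $\mathbb E[(s-\omega')(I-Q')^{-1}\mid s,\omega,y]=(s-\omega)V^{-1}$. Also, $(s,y)$ is independent of $\omega$ given $\omega'$. The claim follows from the tower property.

(b) The law of $s$ given $(y,\omega)$ is its law given $y$, tilted by
$$\exp\big(\langle s,\omega V^{-1}\rangle-\tfrac12\langle s,sQV^{-1}\rangle\big).$$
Since $\mathbb Ee^{\|s\|^2/4}<\infty$, the function $g_Q(y,\omega)$ is smooth in $(Q,\omega)$ for almost every $y$. Differentiating in $\omega$ gives the formula for $J_Q$.

Realize $\omega$ as $sQ+z(QV)^{1/2}$. Then $g_Q$ and $J_Q$ are almost surely continuous in $Q$, and they are locally bounded in every $L^p$. This proves continuity.

Finally, let $\mathsf B_t$ be a matrix Brownian motion, coupled with $s$ as in (a). By (a), the process $g_{Q+tD}(y,\omega+\mathsf B_tD^{1/2})$ is a continuous square-integrable martingale. By Itô's formula, its quadratic variation has density $J\underline DJ$. Taking expectations gives (3.1).

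(c) Put $\Omega=(I-\rho^2Q)^{-1}$, which is bounded. Gaussian regression on $(u,\omega)$ gives
$$\chi=\rho(u-\rho\omega)\Omega V^{1/2}+\sqrt{1-\rho^2}\,z\,\Omega^{1/2},$$
with $z$ standard and independent of $(u,\omega,y)$. Hence $g_Q=\rho(\mathbb E[u\mid y,\omega]-\rho\omega)\Omega$, and $F$ is bounded.

Given $y$, the variable $u$ lies in a set of bounded diameter. This yields (2.1) and the bound on $g_Q$. The law of $u$ given $(y,\omega)$ is its law given $y$, tilted by $\exp(\rho\langle u,\omega\Omega\rangle-\frac{\rho^2}2\langle u,uQ\Omega\rangle)$. Derivatives of its mean are covariances between $u$ and derivatives of this exponent. The $\omega$-derivative is therefore bounded by $K$, and the $Q$-derivative by $K(1+\|u\|+\|\omega\|)$. ∎

### 3.2. Approximation of the channel

**Lemma 3.2.** *Suppose that the outputs $y,y'$ of two channels on the same standard input can be coupled so that $y'=f(y)$ outside an event of probability $p_0$. Then $F'(Q)\preceq F(Q)+Kp_0^{1/4}V^{-1}$ for all $Q$, where $K$ depends only on $\ell$ and $r$.*

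*Proof.* Put $G=\mathbb E[\chi\mid y,\omega]$ and $G'(y',\omega)=\mathbb E[\chi\mid y',\omega]$. Then $V^{1/2}FV^{1/2}=\mathbb E[G^\top G]$, and likewise for $F'$. Let $G'_L=G'\mathbf 1\{\|G'\|\le L\}$ with $L\ge 1$, and let $H=G'_L(f(y),\omega)$. For a unit vector $w$,
$$\mathbb E\|Gw\|^2\ge2\mathbb E\langle Hw,\chi w\rangle-\mathbb E\|Hw\|^2.$$
Replacing $H$ by $G'_L(y',\omega)$ changes the right side by at most $KL^2\sqrt{p_0}$. After this replacement it equals $\mathbb E\|G'_Lw\|^2$, which is at least $\mathbb E\|G'w\|^2-K/L^2$. Take $L=p_0^{-1/8}$. ∎

**Lemma 3.3.** *Under Assumption 1, for every $p_0>0$ there exist $\phi$, $\rho$ and probability measures $\nu_e$, carried by disjoint sets, that satisfy Proposition 2.1(a).*

*Proof.* Put $\epsilon=p_0/3$ and $\mathcal N_\rho\psi(s)=\mathbb E\psi(\rho s+\sqrt{1-\rho^2}z)$. Enumerate as $(\psi_e)$ the finite maxima of piecewise linear tent functions with rational parameters. Every nonnegative lower semicontinuous function is an increasing limit of such functions.

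The function $p(y\mid\cdot)$ equals its lower semicontinuous envelope almost everywhere. Hence, for almost every $y$, there is a least index $e=e(y)$ such that
$$\psi_e\le p(y\mid\cdot)\ \text{a.e.},\qquad\int\psi_e\,d\gamma\ge(1-\epsilon)\int p(y\mid\cdot)\,d\gamma.$$
For all $\rho$ close enough to $1$, depending on $y$, we have $\mathcal N_\rho\psi_e\le\psi_e+\epsilon c_ye^{-K_y\|s\|^2}$. On a large ball this follows from uniform convergence, and outside it from the Gaussian tail bound. It implies
$$(1-\epsilon)\mathcal N_\rho\psi_{e(y)}\le p(y\mid\cdot)\quad\text{a.e.}\tag{3.3}$$

Choose $\rho$ and finitely many indices $e$ so that the sets $\mathcal Y_e=\{y:e(y)=e\text{ and (3.3) holds}\}$ have positive probabilities with sum at least $1-\epsilon$. Integrating $\psi_{e(y)}\le p(y\mid\cdot)$ over $y$ gives $\sum_e\nu(\mathcal Y_e)\psi_e\le1$. Put
$$\phi_e=(1-\epsilon)\nu(\mathcal Y_e)\psi_e,\qquad\nu_e=\nu(\,\cdot\mid\mathcal Y_e).$$
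Then (3.3) is the required domination. The non-exceptional outputs have probability at least $(1-\epsilon)^3\ge1-p_0$. ∎

### 3.3. Proof of Proposition 2.1

Take $\phi,\rho,\nu_e$ from Lemma 3.3. Choose $\rho'>\rho$ so close to $\rho$ that the outputs of $P_{\phi,\rho}$ and $P'$ can be coupled to agree with probability at least $1-p_0$. Lemma 3.2 then gives $F'\preceq F+Kp_0^{1/4}V^{-1}$.

*Step 1: Comparison.* Let $\beta<\varepsilon/3$ and write $V_j^\varepsilon=I-Q_j^\varepsilon$. We have $Q_0\preceq Q_0^\varepsilon$. If $Q_j\preceq Q_j^\varepsilon$, then $V_j^{-1}\preceq(V_{j+1}^\varepsilon)^{-1}$, and monotonicity of $F$ gives
$$V_{j+1}^{-1}\preceq\big[(1+\varepsilon/3)(1-\varepsilon)+K\alpha'p_0^{1/4}\big](V_{j+1}^\varepsilon)^{-1}.$$
The bracket is at most $1$ for small $p_0$, so $Q_j\preceq Q_j^\varepsilon$ for all $j$. Since $F'$ is monotone, bounded and continuous, $Q_j$ increases to a fixed point $Q_*(\beta)\prec I$.

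*Step 2: Stability.* The map $\beta\mapsto Q_*(\beta)$ is nondecreasing, so it is differentiable at some $\beta\in(\varepsilon/6,\varepsilon/3)$. Fix such a $\beta$, and put $\mathcal A=\alpha'\mathcal A_{C(a)-I}$ for the residual law at $Q_*$.

Let $D=V_*^{-1/2}\dot Q_*V_*^{-1/2}\succeq0$. Differentiating the fixed-point equation from the right and using Lemma 3.1(b), we find
$$D=V_*+\mathcal A[D].$$
Hence $D\succ0$, and $\mathcal A[D]\preceq\theta_0D$ for some $\theta_0<1$. Since $\mathcal A$ preserves the Loewner order, it contracts the norm $B\mapsto\|D^{-1/2}BD^{-1/2}\|_{\rm op}$ by the factor $\theta_0$. Since it is self-adjoint, $\|\mathcal A\|\le\theta_0$. Together with Lemma 3.1(c), this proves (c).

*Step 3: Rate.* Put $D_j=V_*^{-1/2}(Q_*-Q_j)V_*^{-1/2}$. By (2.3) and (3.1),
$$I-(I+D_{j+1})^{-1}=\mathcal A[D_j]+o(\|D_j\|).$$
Thus $\|D_j\|\le K\theta^j$ for any fixed $\theta\in(\theta_0,1)$. ∎

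## 4. A Gaussian model with an explicit posterior

Let $n/d\to\alpha$, and let $C_1,\dots,C_n$ belong to a fixed finite set of positive definite operators. Assume that, for some fixed $\theta_1<1$ and all symmetric $B$,
$$\frac1d\sum_{i=1}^n\operatorname{Tr}\big(\underline B(C_i-I)\underline B(C_i-I)\big)\le\theta_1\|B\|^2.\tag{4.1}$$
Define a symmetric matrix $\Lambda$ by
$$\operatorname{tr}(\Lambda B)=\operatorname{tr}B+\frac1d\sum_i\operatorname{Tr}\big(\underline B(C_i-I)\big).$$
Consider the quadratic form on $\mathbb R^{d\times r}$ given by
$$\mathcal H_X(W)=d\operatorname{tr}(\Lambda W^\top W)+\sum_{i=1}^n\big\langle x_iW,(C_i^{-1}-I)\,x_iW\big\rangle.$$
We use the same symbol for the associated symmetric operator. For $\ell=1$ and $\Lambda=I$, it equals $dI-\sum_i(I-C_i^{-1})\otimes x_i^\top x_i$, a shift of the spectral matrix of [12, 18].

For a small constant $\delta_0\in(0,1)$, let $\mathbb G$ be the probability measure
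$$\mathbb G(dX,dW)\propto e^{-\mathcal H_X(W)/2}\,\mathbf 1\{\|W^\top W-I\|\le\delta_0\}\,\gamma(dX)\,dW.$$

**Lemma 4.1.** *If $\delta_0$ is small enough, the following hold.*

*(a) Under $\mathbb G$, write $q=W^\top W$ and $\bar W=\operatorname{pol}(W)$. Then $q=I+O_{\mathbb P}(d^{-1/2})$. Given $W$, we have $x_i=s_i\bar W^\top+\xi_i(I-\bar W\bar W^\top)$, where the $\xi_i$ are standard, the $s_i$ are centered Gaussian with covariance $C_i+O(\|q-I\|)$, and all are independent. One can sample from $\mathbb G$ in polynomial time.*

*(b) W.h.p., $\mathcal H_X\succeq cdI$ and the conditional law of $W$ given $X$ is within $o(1)$ of $\mathcal N(0,\mathcal H_X^{-1})$ in total variation.*

*Proof.* (a) Given $W$, the weight affects only the variables $s_i=x_i\bar W$. It gives them the precision $I+\underline q^{1/2}(C_i^{-1}-I)\underline q^{1/2}$, which is positive definite for small $\delta_0$. The frame $\bar W$ is uniform and independent of $q$.

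Lebesgue measure on $W$ induces the measure $\det(q)^{(d-r-1)/2}dq$. Integrating out the $s_i$, we find that $B=q-I$ has density proportional to $\det(I+B)^{-(r+1)/2}e^{df(B)/2}$ on $\{\|B\|\le\delta_0\}$, where
$$f(B)=\log\det(I+B)-\operatorname{tr}(\Lambda B)-\frac1d\sum_i\log\det\big(I-\underline B(C_i-I)\big).$$
The linear term of $f$ vanishes by the choice of $\Lambda$. By (4.1), the quadratic term is at most $-\frac12(1-\theta_1)\|B\|^2$. Thus $-K\|B\|^2\le f(B)\le-c\|B\|^2$ when $\delta_0$ is small, and
$$\mathbb G(\|q-I\|>t)\le Ke^{-cdt^2}.\tag{4.2}$$
The same bounds allow $B$ to be sampled by rejection from a Gaussian, with acceptance probability bounded below.

(b) Put $\varrho=\delta_0/20$ and $t_0=\varrho^2/(4\sqrt r)$. Split the region $\{\|W^\top W-I\|\le\delta_0\}$ into the part $\mathcal S_0$ where $\|W^\top W-I\|\le t_0$ and the rest $\mathcal S_1$. Every point within distance $2\varrho$ of $\mathcal S_0$ lies in $\mathcal S_0\cup\mathcal S_1$. Let $\pi_X$ be the conditional law of $W$. By (4.2) and Markov's inequality, w.h.p.
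$$\pi_X(\mathcal S_1)\le e^{-c_1d}\tag{4.3}$$
for a constant $c_1>0$. Fix such an $X$, and put $c_2=c_1/(4\varrho^2)$.

Suppose that $\mathcal H_X$ has a unit eigenvector $D$ with eigenvalue at most $c_2d$. For $W\in\mathcal S_0$, choose the sign of $D$ so that $\langle W,\mathcal H_XD\rangle\le0$, and put $W_j=W+j\varrho D$. Then
$$\mathcal H_X(W_j)\le\mathcal H_X(W)+4c_2\varrho^2d,\qquad j=1,2.$$
The second difference of $W_j^\top W_j$ over $j=0,1,2$ is $2\varrho^2D^\top D$. Its norm is at least $8t_0$, so one of $W_1,W_2$ lies in $\mathcal S_1$. Only four translations are involved, and each preserves Lebesgue measure. Therefore
$$\pi_X(\mathcal S_0)\le4e^{2c_2\varrho^2d}\,\pi_X(\mathcal S_1)\le4e^{-c_1d/2},$$
which contradicts (4.3). Hence $\mathcal H_X\succeq c_2dI$.

Now $\pi_X$ is the Gaussian measure $\gamma_X=\mathcal N(0,\mathcal H_X^{-1})$ conditioned on $\mathcal S_0\cup\mathcal S_1$. Write $\gamma_X(\mathcal S_0)=\Phi(z)$, with $\Phi$ the normal distribution function. Gaussian isoperimetry and (4.3) give
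$$\Phi\big(z+\varrho\sqrt{c_2d}\big)\le\gamma_X(\mathcal S_0\cup\mathcal S_1)\le2\Phi(z).$$
By log-concavity, $\Phi(z+t)/\Phi(z)$ decreases in $z$, so this forces $z>-1$ for large $d$. The first inequality then gives $\gamma_X(\mathcal S_0\cup\mathcal S_1)=1-o(1)$. ∎

## 5. Construction of the second-order signal

This section proves Proposition 2.2.

### 5.1. The source channel

We first refine the label so that the conditional covariance takes finitely many values. Then we whiten.

**Lemma 5.1.** *Let $\lambda$ be $\alpha$-stable. There exist $\tau\in(0,1)$, finitely many operators $C_\kappa\succ0$, and a random triple $(a,\kappa,t)$ with $t\in\mathbb R^h$, such that:*

*(a) $\mathbb E[t\mid a,\kappa]=0$, $\operatorname{Cov}(t\mid a,\kappa)=I$, and $\operatorname{Law}(t)\le K\gamma$;*

*(b) $\big(a,C_\kappa^{1/2}(\tau^2t+\sqrt{1-\tau^4}\,z)\big)$ has law $\lambda$, for an independent standard $z$;*

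*(c) $\alpha\|\mathcal A_{C_\kappa-I}\|<1$.*

*Proof.* Split the noise in (2.1) as
$$s=s_1+\tfrac12\Gamma^{1/2}z_3,\qquad s_1=b+\Gamma^{1/2}\big(z_1/\sqrt2+z_2/2\big),$$
with $z_1,z_2,z_3$ independent and standard. Let $\iota=\mathbf 1\{\|z_1\|>L\}$. Given $(a,\iota)$, the variable $s$ is centered, with covariance
$$C(a,\iota)=C(a)+\tfrac12(m_\iota-1)\Gamma,\qquad m_\iota=\mathbb E[\|z_1\|^2\mid\iota]/h.$$
As $L\to\infty$, we have $m_0\to1$, $m_1\to\infty$ and $\mathbb E(m_\iota-1)^2\to0$. Fix $L$ so large that $C(a,0)\succeq0.95\,\Gamma$, that $C(a,1)\succeq2.5\,\Gamma$, and that (2.2) holds for $C(a,\iota)$. The conditional density $p_{a,\iota}$ of $s_1$ is bounded below on the unit ball, uniformly in $(a,\iota)$.

For a symmetric operator $D$, let $\psi_D$ be the even polynomial of degree two, restricted to the unit ball, with $\int\psi_D=0$ and second-moment operator $D$. It depends linearly on $D$.

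Round the entries of $C(a,\iota)$ randomly and without bias to a fine grid, preserving symmetry. Let $\kappa$ index the rounded value $C_\kappa$. Redraw $s_1$ from the density $p_{a,\iota}+\psi_{C_\kappa-C(a,\iota)}$, which lies between $0$ and $2p_{a,\iota}$ if the grid is fine enough. By unbiasedness, the law of $(a,s)$ is unchanged. Given $(a,\iota,\kappa)$, the variable $s$ is now centered with covariance $C_\kappa$.

For a fine enough grid, (c) holds. Moreover, $\Gamma_\kappa=C_\kappa^{-1/2}\Gamma C_\kappa^{-1/2}$ satisfies $\Gamma_\kappa\preceq\frac{10}9I$ when $\iota=0$, and $\Gamma_\kappa\preceq\frac12I$ when $\iota=1$. Choose $\tau$ so that $\Delta_\kappa=\frac14\Gamma_\kappa-(1-\tau^4)I\succ0$ for every $\kappa$, and put
$$t=\tau^{-2}\big(C_\kappa^{-1/2}s_1+\Delta_\kappa^{1/2}z_4\big)$$
with $z_4$ independent and standard. This gives (b) and the moment conditions in (a).

It remains to bound the density of $t$. Its conditional law is at most a constant times the law of a bounded vector plus an independent nondegenerate Gaussian. For $\iota=0$, where $z_1$ is bounded, this Gaussian has covariance $\tau^{-4}(\frac12\Gamma_\kappa-(1-\tau^4)I)\preceq\frac59I$. For $\iota=1$, we drop the conditioning on $z_1$ and obtain the covariance $\tau^{-4}(\Gamma_\kappa-(1-\tau^4)I)\preceq\frac12I$. In both cases the density relative to $\gamma$ is bounded. ∎

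Put $\sigma=\sqrt{1-\tau^2}$, and choose $K_0$ with $\operatorname{Law}(t)\le K_0\gamma/2$. Let $\dagger$ be a new symbol, and let $(u,\tilde y)$ have law
$$K_0^{-1}\operatorname{Law}\big(t,(a,\kappa)\big)+\big(\gamma-K_0^{-1}\operatorname{Law}(t)\big)\otimes\delta_\dagger.$$
Then $u$ is standard. It has conditional mean zero and identity covariance given $\tilde y$, including when $\tilde y=\dagger$.

Let $\tilde s=\tau u+\sigma z$, and let $\widetilde P$ be the conditional law of $\tilde y$ given $\tilde s$. This is a noisy channel of type $(h,1)$ with generative exponent at least three. By Lemma 5.1(b), conditionally on $\tilde y\ne\dagger$,
$$\big(a,\ C_\kappa^{1/2}(\tau\tilde s+\sigma z')\big)\sim\lambda\tag{5.1}$$
for an independent standard $z'$.

### 5.2. The algorithm

Keep the first $n$ samples $(\tilde x_i,(a_i,\kappa_i))$ whose label is not $\dagger$. We call $\kappa_i$ the *class* of sample $i$, and put $C_i=C_{\kappa_i}$. W.h.p., (4.1) holds and every class has size $n_\kappa\ge cn$.

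Draw $X$ from the marginal of $\mathbb G$. Then draw $W^{(1)},\dots,W^{(m)}$ independently from $\mathcal N(0,\mathcal H_X^{-1})$, and let $Uw=\sum_jw_jW^{(j)}$.

Treat each class separately, and put $p=hm$. Let $X_\kappa\in\mathbb R^{n_\kappa\times\ell d}$ have the flattened $x_i$ of the class as its rows. Let $T^{(j)}\in\mathbb R^{n_\kappa\times h}$ have rows $C_\kappa^{-1/2}(x_iW^{(j)})$. Form two $n_\kappa\times p$ matrices:

- $R=[T^{(1)},\dots,T^{(m)}]$, built from the simulation;
- $G$, whose rows list the $m$ columns of each source covariate $\tilde x_i\in\mathbb R^{h\times m}$.

Let $\Pi$ be the projector onto a $p$-dimensional subspace containing the columns of $R$. Draw a standard $n_\kappa\times p$ matrix $Z_0$ and a uniform $n_\kappa\times p$ frame $H$ orthogonal to this subspace. Put
$$Y=\tau R+\sigma\Pi Z_0,\qquad D=G^\top G-Y^\top Y,\qquad\widetilde G=Y+HD^{1/2}.$$
Then $\widetilde G^\top\widetilde G=G^\top G$. Draw $O$ uniformly among the orthogonal matrices with $O\widetilde G=G$. Output $\widehat X_\kappa=OX_\kappa$ for each class, together with the labels $a_i$ and the map $U$.

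### 5.3. The coupling

Fix $v$, and put $W=Uv$ and $\mathsf V=v\otimes I_h$. Given $X$, the matrix $W$ has law $\mathcal N(0,\mathcal H_X^{-1})$. By Lemma 4.1(b), at a cost $o(1)$ in total variation, we may treat $(X,W)$ as a sample from $\mathbb G$ that is independent of the source given the classes. The same lemma gives $\|U\|_{\rm op}\le K$ w.h.p.

Within a class, put $T=R\mathsf V$ and $T^0=G\mathsf V$. Their rows are $C_\kappa^{-1/2}(x_iW)$ and $\tilde x_iv$, respectively. By Lemma 4.1(a) and the moment conditions on $\widetilde P$,
$$T^\top T=n_\kappa I+O_{\mathbb P}(\sqrt n),\qquad T^{0\top}T^0=n_\kappa I+O_{\mathbb P}(\sqrt n).\tag{5.2}$$
Also, $\|X_\kappa\|_{\rm op}\le K\sqrt n$ w.h.p.

*Step 1: The algorithm is well defined.* Given $X$, the $T^{(j)}$ are independent centered Gaussian matrices with covariance at most $KI$. Hence $T^\top T$ is within $O_{\mathbb P}(\sqrt n)$ of $\mathbb E[T^{(1)\top}T^{(1)}\mid X]$. By (5.2), this conditional mean is $n_\kappa(I+o_{\mathbb P}(1))$.

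For each unit $w\in\mathbb R^p$, the vector $Rw$ is therefore conditionally Gaussian with covariance at most $KI$ and expected squared norm $n_\kappa(1+o_{\mathbb P}(1))$, uniformly in $w$. Bernstein's inequality and a net argument [29, Chapter 4] give, w.h.p.,
$$\|R^\top R/n_\kappa-I\|_{\rm op}\le K\sqrt{m/n}+o(1).$$
The same bound holds for $G$, which equals $T^0\mathsf V^\top$ plus an independent standard matrix on $\mathsf V^\perp$. Finally, $\|\Pi Z_0\|_{\rm op}\le\sqrt p\,(2+o(1))+o(\sqrt n)$ w.h.p. Since $\tau<1$, we get $D\succ0$ and $2p\le n_\kappa$ w.h.p., provided $m/d$ is at most a small constant.

*Step 2: The Gram correction is invisible along $\mathsf V$.* Write
$$HD^{1/2}\mathsf V=H_0(\mathsf V^\top D\mathsf V)^{1/2}.$$
Given $X$, $U$, $G$ and $Z_0$, the $n_\kappa\times h$ frame $H_0$ is uniform in the kernel of $\Pi$. Let $N$ be independent, with $N^2$ an $h\times h$ Wishart matrix with $n_\kappa-p$ degrees of freedom. By Lemma A.1(a),
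$$Z=\Pi Z_0\mathsf V+H_0N$$
is standard and independent of $X$, $U$ and the source.

Put $T^*=\tau T+\sigma Z$ and $\widetilde T=\widetilde G\mathsf V$. Since $Y\mathsf V=\Pi T^*$,
$$\mathsf V^\top D\mathsf V=T^{0\top}T^0-T^{*\top}T^*+\sigma^2N^2=\sigma^2N^2+O_{\mathbb P}(\sqrt n).$$
Lemma A.1(b) now gives
$$\|\widetilde T-T^*\|=\big\|(\mathsf V^\top D\mathsf V)^{1/2}-\sigma N\big\|=O_{\mathbb P}(1).\tag{5.3}$$

*Step 3: The law of the rotation.* Let $\mathcal F$ be generated by the labels, by $X$ and $U$, and by the variables $T^0,G^\top G,Z_0,H,N$ of all classes. Given $\mathcal F$, the law of $G$ is invariant under left multiplication by orthogonal matrices fixing $T^0$, independently over the classes. The same is then true of $O$. Since $O\widetilde T=T^0$, the matrix $O$ is conditionally uniform on
$$\{O:O\operatorname{pol}(\widetilde T)=\operatorname{pol}(T^0)\}.$$

By (5.3) and Lemma A.1(c), there is an $\mathcal F$-measurable orthogonal matrix $O_0$ with $O_0\operatorname{pol}(T^*)=\operatorname{pol}(\widetilde T)$ and $\|O_0-I\|=O_{\mathbb P}(n^{-1/2})$. Put $O'=OO_0$. Then
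$$\|OX_\kappa-O'X_\kappa\|=O_{\mathbb P}(1).\tag{5.4}$$
Given $\mathcal F$, the matrix $O'$ is uniform on $\{O':O'\operatorname{pol}(T^*)=\operatorname{pol}(T^0)\}$. This conditional law depends only on $T^*$ and $T^0$.

*Step 4: The exact instance.* Let $\Xi$ have the flattened matrices $x_i(I-\bar W\bar W^\top)$ as its rows. Given $W$, it is standard on $\bar W^\perp$ and independent of $T$, $Z$, $T^0$ and the labels. By Step 3 it is also independent of $O'$. Hence $O'\Xi$ is standard on $\bar W^\perp$ and independent of all these variables.

Decompose $T=\operatorname{pol}(T^*)N_1+H_1N_2$, where $H_1$ is a frame orthogonal to $T^*$ and $N_2\succeq0$. From (5.2) and the independence of $Z$,
$$N_1=\tau\sqrt{n_\kappa}\,I+O_{\mathbb P}(1),\qquad N_2=\sigma\sqrt{n_\kappa}\,I+O_{\mathbb P}(1).$$
Then $O'T=\operatorname{pol}(T^0)N_1+H_2N_2$, where $H_2=O'H_1$ is, given $\mathcal F$, a uniform frame orthogonal to $T^0$.

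Take an independent standard $h\times h$ matrix $Z_1$, and an independent $N'$ whose square is Wishart with $n_\kappa-h$ degrees of freedom. The matrix $Z'=\operatorname{pol}(T^0)Z_1+H_2N'$ is standard and independent of $\mathcal F$, and
$$\|O'T-(\tau T^0+\sigma Z')\|=O_{\mathbb P}(1).\tag{5.5}$$

Define $s_i^{\rm ex}=C_\kappa^{1/2}(\tau\tilde x_iv+\sigma z_i')$, where $z'_i$ is row $i$ of $Z'$, and put
$$x_i^{\rm ex}=s_i^{\rm ex}\bar W^\top+(O'\Xi)_i.$$
By (5.1), the triple $(\mathbf a,X^{\rm ex},\bar W)$ is an instance of $\lambda$. Since $\|W-\bar W\|=O_{\mathbb P}(d^{-1/2})$, we have $\|X(W-\bar W)\|=O_{\mathbb P}(1)$. Combining this with (5.4) and (5.5) gives $\|\widehat X-X^{\rm ex}\|=O_{\mathbb P}(1)$. This proves Proposition 2.2. ∎

## 6. Construction of the first-order signal

### 6.1. One step

Let $\lambda$ be the law of $(a,s)$, and put $\mu=\mathbb E[s\mid a]$. Assume that $\operatorname{Cov}(s\mid a)\preceq KI$ and that $\mathbb E\exp(\|\mu\|^2/b^2)\le2$ for some $b\le K$. Define an $r\times r$ angle matrix by
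$$\Theta=\arctan\big(\alpha'\mathbb E[\mu^\top\mu]\big)^{1/2}.$$
For an independent standard $\zeta$, put
$$o=s\sin\Theta+\zeta\cos\Theta,\qquad s'=(s-\mu)\cos\Theta-\zeta\sin\Theta.\tag{6.1}$$
Let $\lambda'$ be the law of $((a,o),s')$.

Given $n$ labels $(a_i,o_i)$, let $M$ and $Y$ stack the $\mu(a_i)$ and the $o_i$. Put $A=\operatorname{pol}(M)$ and
$$\Psi(X')=(I-AA^\top)\,[\,Y,\ X'\,]+\sqrt{n/\alpha'}\;A\,[(\cos\Theta)^{-1},\ 0\,].$$

**Lemma 6.1.** *Let $X'$ be an instance of $\lambda'$ with frame $W'$, in a dimension $d'$ with $|d'-n/\alpha'|\le\sqrt n$. Put $W=\binom{\sin\Theta}{W'\cos\Theta}$. There is a random matrix $\mathcal E$ with*
$$\mathbb E\|\mathcal E\|^2\le K(1+b^2\log n)$$
*such that $(\mathbf a,\Psi(X')+A\mathcal E,W)$ is, after rotation, an instance of $\lambda$.*

*Proof.* Inverting (6.1) recovers $s_i$ and $\zeta_i$. Let $S$ stack the $s_i$, and put
$$W_\perp=\binom{\cos\Theta}{-W'\sin\Theta},\qquad\widetilde X=[\,Y,\ X'+M\cos\Theta\,W'^\top].$$
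Then $[W,W_\perp]$ is a frame. We have $\widetilde XW=S$, and $\widetilde XW_\perp$ stacks the $\zeta_i$. On the remaining directions, $\widetilde X$ agrees with the Gaussian part of $X'$. So $(\mathbf a,\widetilde X,W)$ is an instance of $\lambda$.

The frame $A$ depends only on $\mathbf a$. Hence $A^\top\widetilde X$ restricted to $W^\perp$ is standard, and independent of $\mathbf a$, $S$ and $(I-AA^\top)\widetilde X$. By Lemma A.1(a), it is the transpose of a uniform frame multiplied on the left by an independent matrix $N$, where $N^2$ is Wishart with $d'$ degrees of freedom. The law of $(I-AA^\top)\widetilde X$ is invariant under rotations fixing $W$. Replacing the uniform frame by $W_\perp$ therefore does not change the law after rotation. Thus
$$X=(I-AA^\top)\widetilde X+A\big(A^\top SW^\top+NW_\perp^\top\big)$$
is an instance of $\lambda$ after rotation, where we take $N$ to be a fresh copy.

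We have $(I-AA^\top)M=0$ and $[(\cos\Theta)^{-1},0]=\tan\Theta\,W^\top+W_\perp^\top$. So $X=\Psi(X')+A\mathcal E$, where, with $\Sigma=\mathbb E[\mu^\top\mu]$,
$$\|\mathcal E\|^2=\big\|A^\top S-(n\Sigma)^{1/2}\big\|^2+\big\|N-\sqrt{n/\alpha'}\,I\big\|^2.$$
The last term has bounded mean by Lemma A.1(b). The covariance bound gives $\mathbb E\|A^\top(S-M)\|^2\le K$.

It remains to compare $A^\top M=(M^\top M)^{1/2}$ with $(n\Sigma)^{1/2}$. Adding $I$ under both square roots costs $O(1)$. Put $\Sigma_n=n\Sigma+I$. By Lemma A.1(b) and independence of the samples,
$$\mathbb E\big\|(M^\top M+I)^{1/2}-\Sigma_n^{1/2}\big\|^2\le n\,\mathbb E\big[\|\mu\|^2\|\mu\Sigma_n^{-1/2}\|^2\big].$$
Now $n\mathbb E\|\mu\Sigma_n^{-1/2}\|^2\le r$ and $\Sigma_n\succeq I$. So, for every $L$, the right side is at most
$$rL^2+n\,\mathbb E\big[\|\mu\|^4\mathbf 1\{\|\mu\|>L\}\big].$$
Take $L^2=4b^2\log n$. ∎

### 6.2. Proof of Proposition 2.3

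*Step 1: The recursion is state evolution.* Let $s$ be standard and $y'\sim P'(\cdot\mid s)$. We construct matrices $L_j$ with $L_j^\top L_j=V_j$, independent standard matrices $\eta_0,\eta_1,\dots$, and decompositions
$$s=\omega_j+\chi_jL_j.$$
Here $\omega_j$ is a linear function of $\eta_0,\dots,\eta_j$, and $\chi_j$ is standard and independent of them. Start from $L_0=\sqrt{1-q_0}\,I$ and $\omega_0=\sqrt{q_0}\,\eta_0$.

Put $g_j=g_{Q_j}(y',\omega_j)$, with $g_{-1}=0$. Let $\lambda_j$ be the law of
$$a_j=(y',\eta_0,\dots,\eta_j),\qquad s^{(j)}=\chi_j-g_{j-1}L_j^\top.$$
Since $\mathbb E[\chi_j\mid a_j]=g_jL_j^\top$, the conditional mean of $s^{(j)}$ is $\mu_j=(g_j-g_{j-1})L_j^\top$. By Lemma 3.1(a) and (2.3), the angle of $\lambda_j$ satisfies
$$\tan^2\Theta_j=L_j(V_{j+1}^{-1}-V_j^{-1})L_j^\top=L_jV_{j+1}^{-1}L_j^\top-I.$$
Hence $L_{j+1}=\cos\Theta_j\,L_j$ satisfies $L_{j+1}^\top L_{j+1}=V_{j+1}$. With a fresh standard $\zeta$, define
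$$\eta_{j+1}=\chi_j\sin\Theta_j+\zeta\cos\Theta_j,\qquad\chi_{j+1}=\chi_j\cos\Theta_j-\zeta\sin\Theta_j,$$
and put $\omega_{j+1}=\omega_j+\eta_{j+1}\sin\Theta_j\,L_j$.

Applied to $\lambda_j$, formula (6.1) gives $o=\eta_{j+1}-g_{j-1}L_j^\top\sin\Theta_j$ and $s'=s^{(j+1)}$. Thus $\lambda_j'=\lambda_{j+1}$, up to an invertible change of label. By Lemma 3.1(c), the conditional covariances are uniformly bounded. By (3.2) and Proposition 2.1(b), Lemma 6.1 applies to $\lambda_j$ with $b=K\theta^{j/2}$.

*Step 2: Initialization.* Extend the construction by an independent increment, so that
$$\omega_*=\omega_k+\eta_*(Q_*-Q_k)^{1/2},\qquad s=\omega_*+\chi_*V_*^{1/2}.$$
Given each label $a=(y',\omega_*)$, the algorithm samples $\eta_0,\dots,\eta_k$ from their Gaussian conditional law given $\omega_*$. This produces the correct joint law, because these variables are independent of $(s,y')$ given $\omega_*$.

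The matrix $O_*=V_k^{1/2}L_k^{-1}$ is orthogonal. Put $g_*=g_{Q_*}(y',\omega_*)$, and let $s_*$ be the residual variable. Then
$$s^{(k)}O_*^\top=(s-\omega_k-g_{k-1}V_k)V_k^{-1/2},\qquad s_*=(s-\omega_*-g_*V_*)V_*^{-1/2}.$$
By (3.2), these differ by $O(\theta^{k/2})=O(d^{-1/2})$ in $L^2$. Let $S^{(k)}$ and $S_*$ be the corresponding stacks. Then
$$X_k=X_*+(S^{(k)}O_*^\top-S_*)W_*^\top,\qquad W_k=W_*O_*$$
is an instance of $\lambda_k$, and $\mathbb E\|X_k-X_*\|^2\le K$. Set $\widehat X_k=\widehat X_*$.

*Step 3: Descent.* For $j=k-1,\dots,0$, let $\widehat X_j$ be a rotation of $\Psi_j(\widehat X_{j+1})$, where $\Psi_j$ is the map of Section 6.1 for $\lambda_j$. Let $(X_j,W_j)$ be the instance given by Lemma 6.1, with the same rotation. Before rotation, their difference is
$$\big[\,0,\ (I-A_jA_j^\top)(\widehat X_{j+1}-X_{j+1})\,\big]-A_j\mathcal E_j.$$
The two terms are orthogonal. Hence
$$\|\widehat X_0-X_0\|^2\le\|\widehat X_k-X_k\|^2+\sum_{j<k}\|\mathcal E_j\|^2.$$
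The sum has mean at most $K\sum_{j<k}(1+\theta^j\log d)=O(\log d)$.

Finally, prepend to both matrices the $r$ columns that stack the $\eta_0$, followed by $d_0$ standard columns. Call the results $\widehat X$ and $X$. Let $W$ stack $\sqrt{q_0}\,I$, a zero block of $d_0$ rows, and $W_0L_0$. Then $XW$ stacks the variables $s$. The complementary combination $\sqrt{1-q_0}\,\eta_0-\sqrt{q_0}\,\chi_0$ is standard and independent of $(s,y')$. So $(\mathbf y',X,W)$ is an instance of $P'$, and (2.4) holds.

Let $\mathsf E$ be the composition of the coordinate embeddings and rotations used above. Then
$$\mathsf E^\top W=W_k\cos\Theta_{k-1}\cdots\cos\Theta_0\,L_0=W_kL_k=W_*V_k^{1/2}.$$
Thus $B=(I-\mathsf E\mathsf E^\top)W$ satisfies $B^\top B=I-V_k=Q_k$, which is (2.5). ∎

## 7. Proofs of the main results

### 7.1. Proof of Theorem 1.1

Choose $\varepsilon\in(0,1)$ with $\lim_jQ_j^\varepsilon\preceq Q_{\rm AMP}+\frac\delta2I$. Fix $p_0$ and $\varepsilon_1$ small in terms of $\varepsilon,\alpha,\ell,r$, and apply Proposition 2.1. Apply Proposition 2.2 to $\lambda_*$ with $n'$ samples in dimension $d_*$, and then apply Proposition 2.3. This determines $\widetilde P$ and $m=\lfloor cd\rfloor$. From $O(m)$ source samples we obtain $\widehat X$, coupled with an instance $(\mathbf y',X,W)$ of $P'$, such that
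$$\|\widehat X-X\|^2=O_{\mathbb P}(\log d).\tag{7.1}$$
Keep only the first $\lfloor\alpha d\rfloor$ samples.

*Step 1: Completing an exact instance.* We first describe a randomized procedure that turns $(\mathbf y',X)$ into an input for the estimator.

Put $\rho_1=\rho/\rho'<1$, and replace $X$ by $\rho_1X+\sqrt{1-\rho_1^2}\,\Xi$ with a fresh standard $\Xi$. The result is an instance of $P_{\phi,\rho}$ with the same frame.

Replace each non-exceptional label $e$ by a draw from $\nu_e$. Delete each exceptional sample, and draw for it a fresh pair $(s,y)$ from the normalized remainder
$$\Big(P(dy\mid s)-\sum_eP_{\phi,\rho}(e\mid s)\nu_e(dy)\Big)\gamma(ds).$$
By Proposition 2.1(a), the pairs $(s_i,y_i)$ are now independent with the law prescribed by $P$.

We still need covariates for the fresh pairs, and we need the hints. Let $S_0$ stack the fresh values of $s$ and $\lfloor\varepsilon_1d\rfloor$ standard rows of length $r$. Let $\Xi_0$ be standard, with the same number of rows and $d-r$ columns. Since $q_0\ge\varepsilon/7$ and $p_0,\varepsilon_1$ are small, w.h.p. $S_0$ has at most $d_0$ rows, $\|S_0\|^2\le q_0d/2$, and $\Xi_0\Xi_0^\top\succeq(d/2)I$. Define the new rows by
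$$X_{\rm new}=\Big[\,q_0^{-1/2}S_0,\ \ \big(\Xi_0\Xi_0^\top-(q_0^{-1}-1)S_0S_0^\top\big)^{1/2},\ \ 0\,\Big].$$
The form of the first $r+d_0$ rows of $W$ gives
$$X_{\rm new}W=S_0,\qquad X_{\rm new}(I-WW^\top)X_{\rm new}^\top=\Xi_0\Xi_0^\top.$$
A Haar rotation fixing $W$ therefore makes the new rows standard on $W^\perp$. It preserves the law of the other rows and leaves the two groups independent on $W^\perp$.

Now rotate all rows together. Up to total variation $o(1)$, we obtain the model (1.1) with $\lfloor\varepsilon_1d\rfloor$ hints. Run the estimator and rotate its output back. Call the run *successful* if $\operatorname{Ov}(\widehat W)\not\preceq Q_{\rm AMP}+\delta I$.

*Step 2: Removing the error.* Condition on everything constructed before Step 1. Let $\pi$ and $\hat\pi$ be the success probabilities when the procedure is applied to $X$ and to $\widehat X$, respectively. By (1.2), $\mathbb E\pi\ge\delta-o(1)$. The procedure begins by adding Gaussian noise, so Lemma A.1(d) gives
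$$\hat\pi\ge\pi^2\exp\Big(-\frac{\rho_1^2\|\widehat X-X\|^2}{1-\rho_1^2}\Big).$$
By (7.1), there is a constant $K_1$ such that $\hat\pi\ge d^{-K_1}$ with probability at least $\delta/4$. Run the procedure $d^{K_1+1}$ times on $\widehat X$. With probability at least $\delta/5$, some run is successful. These repetitions use no further source samples.

*Step 3: Extracting a candidate.* In a successful run, use (2.5) to write $W^\top\widehat W=M_1+M_2$, where
$$M_1=B^\top\widehat W,\qquad M_2=V_k^{1/2}W_*^\top\mathsf E^\top\widehat W.$$
We have $M_1M_1^\top\preceq Q_k\preceq Q_{\rm AMP}+\frac\delta2I$. Both $M_1$ and $M_1+M_2$ have operator norm at most one, so
$$\|\operatorname{Ov}(\widehat W)-M_1M_1^\top\|_{\rm op}\le2\|M_2\|_{\rm op}.$$
Success therefore forces $\|M_2\|_{\rm op}\ge\delta/4$. Hence some entry $(i,j)$ of $W_*^\top\mathsf E^\top\widehat W$ has absolute value at least $\delta/(4r)$.

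Let $U^*$ be the adjoint of $U$, and let $\mathbf e_i$ be the coordinate vectors of $\mathbb R^r$. Since $\|W_*-Uv\|=o_{\mathbb P}(1)$, the vector
$$U^*\big(\mathsf E^\top\widehat W\mathbf e_j\mathbf e_i^\top\big)\in\mathbb R^m$$
has norm at most $K$ and inner product with $v$ at least $\delta/(5r)$ in absolute value.

List these vectors, normalized, for all $i,j$ and all runs. The analysis holds for every fixed $v$, so we may repeat the construction on a constant number of independent batches. We also repeat it for each of the boundedly many $d$ with $\lfloor cd\rfloor=m$. With probability at least $0.95$, the resulting list of polynomial length contains a unit vector whose correlation with $v$ is at least a constant.

*Step 4: Selection.* If the output of $\widetilde P$ were independent of its input, the list would be independent of $v$. This is impossible for large $m$, by concentration on the sphere. So there are a box $\mathcal B$ of labels and a product Hermite polynomial $\mathrm{He}$ on $\mathbb R^h$, of total degree $j\ge1$, such that
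$$c_0=\mathbb E\big[\mathbf 1_{\mathcal B}(\tilde y)\,\mathrm{He}(\tilde xv)\big]\ne0.$$
For every unit vector $w$, Mehler's formula gives
$$\mathbb E\big[\mathbf 1_{\mathcal B}(\tilde y)\,\mathrm{He}(\tilde xw)\big]=c_0\langle v,w\rangle^j.$$
Estimate this expectation from $m$ fresh samples. The summands have moments of all orders bounded uniformly in $w$. By Markov's inequality with a high moment, the estimates are w.h.p. accurate to $o(1)$ on the whole list. Return the vector with the largest estimate in absolute value. ∎

### 7.2. Proofs of Theorem 1.2 and Corollary 1.3

Suppose that AMP($\ell,r$) fails. Then some polynomial-time estimator satisfies (1.2), for some $\delta>0$ and infinitely many $d$. By Theorem 1.1, GE($\ell r$) fails.

Next, consider a channel of any type with $\mathbb E[s\mid y]=0$, and put $\mathcal A=\mathcal A_{\operatorname{Cov}(s\mid y)-I}$. We claim that
$$\alpha\|\mathcal A\|<1\quad\Longrightarrow\quad Q_{\rm AMP}(\alpha)=0.\tag{7.2}$$
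Let $D=\sum_{j\ge0}(\alpha\mathcal A)^j[I]$, so that $D\succeq I$ and $\alpha\mathcal A[D]=D-I$. Since $F(0)=0$, formula (3.1) gives
$$\alpha F(tD)=t(D-I)+o(t).$$
For small $t$ and $\varepsilon\le t/2$, it follows that $\varepsilon I+\alpha F(tD)\preceq tD$. Moreover, $Q_{j+1}^\varepsilon\preceq\varepsilon I+\alpha F(Q_j^\varepsilon)$. By induction, $Q_j^\varepsilon\preceq tD$ for all $j$. Letting $t\downarrow0$ proves (7.2).

A noisy channel with generative exponent at least three satisfies Assumption 1 and has $\mathcal A=0$. So (7.2) shows that AMP($\ell,1$) implies GE($\ell$), which completes the proof of Theorem 1.2. Corollary 1.3 follows from Theorem 1.2 and (7.2). ∎

## Appendix A. Auxiliary results

**Lemma A.1.**

*(a) If $Z$ is a standard $n\times h$ matrix with $n\ge h$, then $\operatorname{pol}(Z)$ is a uniform frame independent of the Wishart matrix $Z^\top Z$. Moreover, $\mathbb E\|Z^\top Z-nI\|^2=nh(h+1)$.*

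*(b) If $A\succeq0$ and $B\succ0$, then $\|A^{1/2}-B^{1/2}\|\le\|(A-B)B^{-1/2}\|$.*

*(c) If $H,H'$ are $n\times h$ frames with $n>h$, there is an orthogonal matrix $O$ with $OH=H'$ and $\|O-I\|\le K_h\|H-H'\|$.*

*(d) If $Z$ is standard, $\Delta$ is deterministic and $\mathcal S$ is measurable, then $\mathbb P(Z+\Delta\in\mathcal S)\ge\mathbb P(Z\in\mathcal S)^2e^{-\|\Delta\|^2}$. The same holds for randomized events.*

*Proof.* Part (a) follows from rotational invariance and a direct computation.

For (b), let $(\alpha_i,u_i)$ and $(\beta_j,w_j)$ be the eigenpairs of $A$ and $B$. In these bases, the two matrices have entries
$$(\sqrt{\alpha_i}-\sqrt{\beta_j})\langle u_i,w_j\rangle\qquad\text{and}\qquad(\alpha_i-\beta_j)\beta_j^{-1/2}\langle u_i,w_j\rangle.$$
The second is at least as large in absolute value.

For (c), match the columns one at a time by plane rotations that fix the columns already matched. Each rotation is within a constant times the current column error of the identity.

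Part (d) is the Cauchy–Schwarz inequality applied to the Gaussian likelihood ratio, whose second moment is $e^{\|\Delta\|^2}$. ∎
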